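\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Identification of the Frobenius Manifolds of Double Mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quantum cohomology of a Calabi-Yau manifold is an
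invariant of cutting and pasting. Up to analytic continuation and the choice
of a flat structure, its Frobenius manifold depends only on the class of the
manifold in the Grothendieck ring of varieties, taken modulo $\bL-1$ and
modulo varieties of smaller Hodge level. In particular, $\bL$-equivalent
Calabi-Yau manifolds, which need not be birational or deformation equivalent,
have the same A-model. The result also applies to the geometric phases of
a gauged linear sigma model and to fibrations with $\bL$-equivalent generic
fibres.
\end{abstract}
\maketitle

One form of the Mirror Conjecture asks for an isomorphism between two
Frobenius manifolds: the quantum cohomology of a Calabi-Yau manifold, and the
Frobenius manifold which Barannikov-Kontsevich \cite{Bar-Kon} attach to its
mirror (see Manin \cite{Man}). An early identification of Frobenius manifolds
of different origin is due to Cao-Zhou \cite{Cao-Zho}, who compared two
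constructions on one K\"ahler manifold. The conjecture also predicts
identifications between different manifolds. The moduli space of a mirror
family can have several points of maximal degeneration, belonging to different
Calabi-Yau manifolds $X$ and $X'$. These are called {\em double mirrors}, and
their quantum cohomologies should be analytic continuations of each other.

The first example with no birational map was found by R{\o}dland \cite{Rod}.
It consists of a linear section of the Grassmannian $G(2,7)$ and a linear
section of a Pfaffian variety. His prediction was confirmed by computing the
two sides separately \cite{Tjo, BCK}. Hori-Tong \cite{Hor-Ton} explained it by
the phases of a gauged linear sigma model, in the sense of Witten \cite{Wit}.
Later Borisov \cite{Bor} found a relation between the classes of these two
threefolds in the Grothendieck ring $K_0$ of complex varieties. Write $\bL$ for
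the class of the affine line. Two varieties are called {\em $\bL$-equivalent}
if $\bL^k([X]-[X'])=0$ for some $k$. Many such pairs of Calabi-Yau manifolds
are now known; see for instance \cite{IMOU, Kuz-Shi, Shi-Zha}.

In this paper we prove that a relation of this kind forces the identification,
in every dimension and with no knowledge of a mirror. The {\em level} of a
smooth projective variety is the largest $p-q$ with $h^{p,q}\neq 0$. Let
$\cN_n\subset K_0$ be the subgroup generated by $(\bL-1)K_0$ and the smooth
projective varieties of level less than $n$. It contains every variety of
dimension less than $n$. Our main result is that {\em if $X$ and $X'$ are
projective Calabi-Yau $n$-folds with
$$[X]-[X']\in \cN_n,$$
then their big quantum connections are analytic continuations of each other}
(Theorem \ref{thm:main}). The identification preserves the quantum product on
the whole cohomology, the unit, the Euler field and the pairing of the
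connection. It induces an identification of the two A-model variations of Hodge
structure over the K\"ahler moduli spaces (Theorem \ref{thm:small}). The first
theorem holds more generally for manifolds with nef canonical class. In
\S\ref{sec:examples} we verify the hypothesis for Pfaffian-Grassmannian pairs,
for an infinite series of pairs in isotropic Grassmannians, for fibrations with
$\bL$-equivalent generic fibres, and for geometric phases.

The general comparison theorems in the literature start from a birational map.
We mention Li-Ruan \cite{Li-Rua} for threefolds, Lee-Lin-Wang \cite{LLW} for
simple flops, Coates-Iritani-Jiang \cite{CIJ} for toric wall-crossings, and
McLean \cite{McL1} for the small quantum rings of birational Calabi-Yau
manifolds. Birational manifolds satisfy our hypothesis trivially, but our
concern is with pairs for which there is no such map.

The closest work to ours is the theory of atoms of
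Katzarkov-Kontsevich-Pantev-Yu \cite{KKPY}. They split the quantum connection,
over a non-archimedean field, by the eigenvalues of the Euler field. By
Iritani's theorem \cite{Iri-B} the pieces are additive under blow-ups, and the
piece of a Calabi-Yau manifold is recognized by its Hodge level. We take these
ideas from them. We carry them out over $\bC$, obtain a homomorphism on $K_0$,
and show that an equality of atoms gives an analytic continuation of
Gromov-Witten potentials.

For this the potentials must converge, as conjectured by Kontsevich-Manin
\cite{Kon-Man}. The published results treat special classes of varieties
\cite{Iri-L, Zin, Iri-T}, or give factorial bounds in general \cite{McL2}. So
we begin by proving the bound that we need. As in McLean \cite{McL2}, we
compare with projective space through Siebert's formula, and as in
\cite{Zin, Iri-T} we finish by localization. The factorials are avoided by
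using the positivity of certain vector bundles.

As in Coates-Iritani-Tseng \cite{CIT}, the two Frobenius structures are two
flat trivializations of one connection, and we do not claim that their flat
coordinates agree. We prove nothing about higher genus or integral structures,
nor that a derived equivalence implies our hypothesis.

\section{The Frobenius manifold of a projective manifold}

Throughout, $X$ is a connected smooth complex projective variety. The letter
$C$ denotes constants which depend only on $X$ and on choices made for $X$.

\subsection{The quantum connection}
We regard $H(X)=H^*(X,\bC)$ as a supermanifold. Functions on it are polynomials
in the odd coordinates with holomorphic coefficients. Let $\tau_k$ be the
component of degree $k$ of $\tau\in H(X)$. The quantum product is defined by
the genus zero Gromov-Witten invariants:
\begin{equation}\label{eqn:product}
(a*_\tau b,c)=\sum_{\beta}\sum_{m\geq 0}\frac{e^{\tau_2\cdot\beta}}{m!}
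\langle a,b,c,\tau-\tau_2,\dots,\tau-\tau_2\rangle_{m+3,\beta}.
\end{equation}
The Euler field is $E=c_1(X)+\sum_k(1-k/2)\tau_k$, and $\mu$ is the operator
$(k-\dim X)/2$ on $H^k(X)$. The {\em quantum connection} on the trivial bundle
with fibre $H(X)$ is
$$\nabla_v=\partial_v+z^{-1}\,v*,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}E*+\mu .$$
It is flat and preserves the pairing $(a(-z),b(z))$. The circle $T$ acts on
$H^{p,q}(X)$ with weight $p-q$. All of the above is $T$-invariant, because
virtual classes are algebraic. The fixed subspace is
$H(X)^T=\oplus_p H^{p,p}(X)$.

\subsection{Positive bundles on the space of stable maps}
Embed $X$ as a proper subvariety of $\bP^N$, with hyperplane class $h$. For
$d\geq 1$ let $M=\Mbar_{0,m}(\bP^N,d)$, a smooth irreducible Deligne-Mumford
stack, and let $M_X\subset M$ be the closed substack of maps to $X$. Write
$\pi$ for the universal curve and $f$ for the universal map.

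Call a cohomology class {\em positive} if the cap product with it takes classes
of effective $\bQ$-cycles to classes of effective $\bQ$-cycles. Write
$\alpha\prec\Theta$ if $\alpha=\alpha^+-\alpha^-$ with $\alpha^+$, $\alpha^-$
and $\Theta-\alpha^+-\alpha^-$ positive. This relation is compatible with
products.

Call a vector bundle $W$ on a proper stack {\em almost generated} if, for every
projective variety $B$ mapping to the stack, there is a generically finite
surjection $B'\to B$ of projective varieties such that the pullback of $W$ to
$B'$ is globally generated. Sums, quotients and pullbacks of such bundles are
almost generated. The homogeneous parts of $c(W)$ and of
$s(W)=c(W^\vee)^{-1}$ are then positive. Indeed, this holds for globally
generated bundles \cite[\S 12.1]{Ful}, and we may push forward from $B'$ and
divide by the degree. In particular $c(W^\vee)\prec c(W)$ and
$c(W)^{-1}\prec s(W)$.

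Let $F$ be a bundle on $X$ or on $\bP^N$ with $F(-1)$ globally generated. Then
$f^*F^\vee$ has no sections on any stable map of positive degree. Hence
$$W_F=\pi_*(\omega_\pi\otimes f^*F)=(R^1\pi_*f^*F^\vee)^\vee$$
is a vector bundle. It is exact in $F$ and commutes with forgetting marked
points. We put $W_k=W_{\cO(k)}$ for $k\geq1$. This bundle on $M$ has rank
$kd-1$.

\begin{lemma}\label{lem:generated}
The bundle $W_k$ is almost generated.
\end{lemma}

\begin{proof}
Let $B\to M$ be given and let $b\in B$. For a general form $p$ of degree $k$,
the section $f^*p$ has $kd$ simple zeros on the curve over $b$, away from the
nodes and marked points. This remains true over an open set $U\ni b$. Ordering
the zeros gives a finite \'etale cover of $U$, which maps to
$B\times_M\Mbar_{0,m+kd}(\bP^N,d)$. Its image is closed over $U$. Take a
projective variety $B'$ which is generically finite over a component of the
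closure of the image.

Over $B'$ we have a family of curves with new marked points
$x_1,\dots,x_{kd}$, and $f^*p$ vanishes at them. Over $U$ they are exactly the
zeros of $f^*p$. Since the genus is zero, there is a unique section $\eta_i$ of
$\omega_\pi(x_1+x_i)$ with residues $-1$ at $x_1$ and $1$ at $x_i$. The
products $f^*p\cdot\eta_i$, for $2\leq i\leq kd$, are sections of $W_k$ on all
of $B'$, and they form a basis over $U$. Now cover $B$ by finitely many such
$U$, and take a component of the fibre product of the corresponding $B'$ which
dominates $B$.
\end{proof}

By a {\em standard class} we mean a finite product of classes $c(W_k)$ and
$s(W_k)$, whose list of factors does not depend on $m$ or $d$. The normal
bundle $N_X$ of $X$ in $\bP^N$ is globally generated, so $V=\pi_*f^*N_X$ is a
vector bundle on $M_X$.

\begin{lemma}\label{lem:dominate}
There is a standard class $\Theta$ with $c(V)\prec\Theta$. This remains true
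after pullback to any stack proper over $M_X$.
\end{lemma}

\begin{proof}
Put $G=N_X^\vee$ and choose exact sequences of bundles
$$0\to R\to\cO(-a)^{e}\to G\to0,\qquad 0\to R'\to\cO(-a')^{e'}\to R\to 0.$$
For large $k$ we may twist by $\cO(k)$ and apply $W$. By Lemma
\ref{lem:generated}, $W_{G(k)}$ and $W_{R(k)}$ are almost generated, and
$W_{k-a}^{e}$ is an extension of the first by the second. Hence
$c(W_{G(k)})\prec c(W_{k-a})^e$ and $s(W_{G(k)})\prec s(W_{k-a})^e$.

Since $[\cO(1)]-1$ is nilpotent in $K^0(X)$, we can write
$[G]=\sum_i\epsilon_i[G(k_i)]$ with integers $\epsilon_i$ and all $k_i$ large.
Dualizing and applying $R\pi_*f^*$ gives
$c(V)=\prod_i c(W_{G(k_i)}^\vee)^{-\epsilon_i}$. Each factor has just been
bounded.
\end{proof}

\begin{lemma}\label{lem:zero}
There are $k$ and $l$, independent of $m$ and $d$, such that $M_X$ is the zero
scheme of a section of $W=W_k^{\oplus l}$.
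\end{lemma}

\begin{proof}
Let $X$ be cut out, as a scheme, by forms of degree $e$. Then $M_X$ is the zero
scheme of the induced section of a sum of copies of $\pi_*f^*\cO(e)$.
Multiplication by the pullbacks of the forms $y_idy_j-y_jdy_i$, where the $y_i$
are the homogeneous coordinates, maps $\pi_*f^*\cO(e)$ to a sum of copies of
$W_{e+2}$. A section in the kernel of this map at a point vanishes on every
non-contracted component. It is constant on each connected contracted subcurve,
so it vanishes there as well. The map is therefore the inclusion of a
subbundle.
\end{proof}

\subsection{Comparison with projective space}
Put $\eta=\prod_{i=1}^m\ev_i^*(1+h+\dots+h^N)$. For $\alpha\in H(X)$, let
$\|\alpha\|$ be the supremum of the pointwise norm of its harmonic
representative, for the Fubini-Study metric.

\begin{proposition}\label{prop:compare}
There is a standard class $\Theta'$ such that
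$$\sum_{h\cdot\beta=d}|\langle\alpha_1,\dots,\alpha_m\rangle_{m,\beta}|
\leq\prod_i\|\alpha_i\|\int_M\eta\,\Theta'.$$
\end{proposition}

\begin{proof}
On each component of $M_X$, the virtual class is the part of expected dimension
of $c(V)\cap s(M_X,M)$, where $s(M_X,M)$ is the Segre class; see Siebert
\cite{Sie} and \cite{McL2}. Let $b:\widetilde M\to M$ be the blow-up along
$M_X$, with exceptional divisor $D$. By Lemma \ref{lem:zero}, $\cO(D)$ is a
subbundle of $b^*W$. The quotient $Q$ is almost generated, and
$c(W)=(1+D)c(Q)$. Therefore
$$s(M_X,M)=b_*\big(c(W)^{-1}c(Q)\cap[D]\big).$$
By Lemma \ref{lem:dominate}, the virtual class is a difference $Z^+-Z^-$ of
effective $\bQ$-cycles, and
$b_*(\Theta\, s(W)c(Q)\cap[D])-Z^+-Z^-$ is effective.

For an effective cycle $Z$, the integral over $Z$ of $\prod\ev_i^*\alpha_i$ is
at most $\prod\|\alpha_i\|$ times the volume of $\ev_*Z$ in $X^m$. By
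Wirtinger's theorem this volume is
$\int_Z\exp(\sum\ev_i^*h)\leq\int_Z\eta$. So the sum in the proposition is at
most $\prod\|\alpha_i\|$ times
$$\int_D\eta\,\Theta\, s(W)c(Q)
=\int_{\widetilde M}\eta\,\Theta\, s(W)\big(c(W)-c(Q)\big)
\leq\int_M\eta\,\Theta\, s(W)c(W).\qedhere$$
\end{proof}

\begin{lemma}\label{lem:localization}
For a standard class $\Theta'$ we have $\int_M\eta\,\Theta'\leq m!\,C^{m+d}$.
\end{lemma}

\begin{proof}
We localize for the diagonal torus of $\bP^N$, taking as weights distinct
complex numbers $\lambda_0,\dots,\lambda_N$ of modulus one. Multiply the part
of complex degree $j$ of the equivariant class $\eta\Theta'$ by $u^j$. Our
integral is then the coefficient of $u^{\dim M}$ in the equivariant integral.

By the normalization sequence, the restriction of $W_k$ to a fixed locus is
rationally a sum of $kd-1$ characters, with values of modulus at most $k$. So
on a disc $|u|\leq u_0$, with $u_0$ independent of $m$ and $d$, the integrand
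restricts to a holomorphic scalar function of modulus at most $C^{m+d}$. By
Cauchy's inequality and $\dim M\leq C(m+d)$, it suffices to bound
$\sum_\Gamma|c_\Gamma|$. Here $\Gamma$ runs over the decorated trees which
label the fixed loci, and $c_\Gamma$ is the integral of the inverse Euler class
of the normal bundle.

By Kontsevich's formula \cite{Kon}, $|\Aut\Gamma|\,c_\Gamma$ is a product over
edges and vertices. An edge of degree $\delta$ from $i$ to $j$ contributes
$$\frac{(-1)^\delta\delta^{2\delta-1}}
{\delta!^2(\lambda_i-\lambda_j)^{2\delta}}
\prod_{l\neq i,j}\prod_{a=0}^{\delta}
\Big(\frac{a\lambda_i+(\delta-a)\lambda_j}{\delta}-\lambda_l\Big)^{-1}.$$
This is bounded by $C^\delta$, since no three of the $\lambda_i$ are collinear.
Consider a vertex over $i$, with $s$ edges of degrees $\delta_a$ leading to
$j_a$, and with $t-s$ marked points. It contributes
$$\prod_{l\neq i}(\lambda_i-\lambda_l)^{s-1}\cdot
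w_1\cdots w_s\,(w_1+\dots+w_s)^{t-3},\qquad
w_a=\frac{\delta_a}{\lambda_i-\lambda_{j_a}}.$$
If $t\geq3$, we use $x^{t-3}\leq(t-3)!\,e^x$. If $t\leq2$, then
$|w_1+\dots+w_s|$ is bounded below, again because no three weights are
collinear. In both cases the contribution is at most
$(t-1)!\,C^{t+\sum\delta_a}$.

Finally, $\sum_\Gamma|\Aut\Gamma|^{-1}\prod_v(t_v-1)!$ is a weighted count of
decorated trees with a cyclic order of the edges and marked points at each
vertex. The number of planar trees with at most $d+m$ edges and legs is at most
$C^{m+d}$. The degrees and the fixed points can be assigned in at most $C^d$
ways, and the legs can be labelled in $m!$ ways.
\end{proof}

\subsection{Convergence of the quantum product}
For a constant $c>0$, let $\Omega_X$ be the set of $\tau\in H(X)^T$ such that
$$-\operatorname{Re}\tau_2-c\log\Big(2+\sum_{k\geq4}\|\tau_k\|\Big)h$$
is a K\"ahler class. It is open. It is also connected, since any path can be
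moved into it by subtracting a multiple of $h$.

\begin{theorem}\label{thm:convergence}
For large $c$, the series \eqref{eqn:product} converges absolutely and locally
uniformly on a neighbourhood of $\Omega_X$ in $H(X)$.
\end{theorem}

\begin{proof}
Consider the terms with $h\cdot\beta=d\geq1$. They do not involve $\tau_0$, and
there are only finitely many odd coordinates. Since $|c_1(X)\cdot\beta|\leq Cd$,
the dimension axiom gives $m\leq Cd$ in every nonzero term. By Proposition
\ref{prop:compare} and Lemma \ref{lem:localization}, the absolute values of
these terms add up to at most
$(2+\sum_{k\geq4}\|\tau_k\|)^{Cd}\max_\beta|e^{\tau_2\cdot\beta}|$. This decays
geometrically in $d$ when $c>C$.
\end{proof}

Any two of the domains $\Omega_X$ obtained from different choices intersect, so
the choices will not matter.

\section{Cutting and pasting of quantum connections}

\subsection{Atoms}
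A {\em base} is a connected open subset $B$ of $V^T$, where $V$ is a finite
dimensional super vector space with a linear action of $T$, and $V^T$ is even.
Functions, bundles and maps on $B$ are understood to be defined on a
neighbourhood of $B$ in $V$, but {\em points} and {\em paths} lie in $B$
itself. A {\em submersion} of bases is a $T$-equivariant holomorphic map with
surjective differential. It is an open map on points.

A {\em connection} over $B$ is a $T$-equivariant locally free
$\cO[[z]]$-supermodule $\cF$ of finite rank, with an invariant flat connection
$\nabla$ and an invariant flat nondegenerate pairing, sesquilinear for
$z\mapsto-z$. We require that $z^2\nabla_{\partial_z}$, and $z\nabla_v$ for
vector fields $v$ on the base, preserve $\cF$. Let $\cU$ be the endomorphism of
$\cF/z\cF$ induced by $-z^2\nabla_{\partial_z}$. By Theorem
\ref{thm:convergence}, the quantum connection is a connection $\cF_X$ over
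$\Omega_X$, with $\cU=E*$. The next lemma is well known (cf.\ \cite{HYZZ}).

\begin{lemma}\label{lem:split}
Near a point $p$, a connection is in a unique way a direct sum of connections
which lifts the decomposition into generalized eigenspaces of $\cU(p)$.
\end{lemma}

\begin{proof}
Choose a frame in which $\cU$ is block diagonal near $p$. The operator $\ad\cU$
is invertible on off-diagonal matrices, on a fixed neighbourhood of $p$. So
$z^2\nabla_{\partial_z}$ can be made block diagonal order by order in $z$. By
flatness, the lowest order term in $z$ of the off-diagonal part of $z\nabla_v$
commutes with $\cU$, and hence is zero. The same argument shows that the blocks
are orthogonal and unique. Uniqueness implies that they are $T$-invariant.
\end{proof}

Call a connection {\em primary} if $\cU$ has a single eigenvalue at every
point. On primary connections, consider the equivalence relation generated by
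$\cF\sim g^*\cF$ for submersions $g$. These include isomorphisms and open
inclusions. Following \cite{KKPY}, we call an equivalence class an {\em atom}.
The rank of an atom is well defined, and so is its {\em level}, the largest
weight of $T$ in a fibre of $\cF/z\cF$. Let $\cA$ be the free abelian group on
the set of atoms.

Let $\cF$ be any connection. The points where the number of distinct
eigenvalues of $\cU$ is maximal form a connected dense open subset of $B$. Near
such a point, the summands in Lemma \ref{lem:split} are primary. The sum of
their classes in $\cA$ is locally constant, so it is an invariant $\chi(\cF)$.
Clearly $\chi(g^*\cF)=\chi(\cF)$ for a submersion $g$. Also
$\chi(\cF\oplus\cF')=\chi(\cF)+\chi(\cF')$ if the spectra of $\cU$ and $\cU'$
are disjoint at some point. We put $\chi(X)=\chi(\cF_X)$. The atoms which occur
in $\chi(X)$ have level at most the level of $X$.

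\subsection{Blow-ups}
Let $\varphi:Y\to X$ be the blow-up along a connected smooth subvariety $Z$ of
codimension $r\geq2$, with exceptional divisor $D$. Let $Q$ be the Novikov
variable of $X$, and let $q$ be another variable. Replace the Novikov monomials
of $Y$ and $Z$ by $Q^{\varphi_*\beta}q^{-D\cdot\beta}$ and
$Q^{\beta}q^{-c_1(N_{Z/X})\cdot\beta/(r-1)}$. We use the following theorem of
Iritani \cite[Theorems 1.1 and 5.18]{Iri-B}, with the supplement
\cite[\S\S1, 3]{Iri-N}.

{\em There is a formal map
$$\Phi=(\tau,\varsigma_1,\dots,\varsigma_{r-1}):
H(Y)\to H(X)\oplus H(Z)^{r-1}$$
with invertible Jacobian, and there is an isomorphism $\Psi$ from the formal
quantum connection of $Y$ to the sum of the pullbacks of those of $X$ and $Z$
by $\tau$ and the $\varsigma_j$. With $t$ the coordinate on $H(Y)$, they are
defined over $\bC[q^{\pm1/(2r-2)}][[Q,t]]$ and
$\bC[q^{\pm1/(2r-2)}][[Q,t]][[z]]$ respectively. They respect the parity and
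the action of $T$. The map $\Psi$ preserves the pairing, and commutes with the
connection in the directions $t$, $Q$ and $z$.}

The constant term of $\Phi$ is not zero. The pullbacks make sense because each
coefficient of $Q^\beta$ in the quantum product is an entire function of the
parameter.

We must show that $\Phi$ and $\Psi$ converge. The factorial weights in the next
proof are modelled on Iritani's estimates in \cite{Iri-L}. A series
$\sum f_kz^k$ is {\em Gevrey} if $\sum|f_k|\rho^k/k!<\infty$ for some $\rho>0$.

\begin{lemma}\label{lem:gauge}
Let $x$ be a finite set of even and odd variables, and let $\theta$ be the
radial vector field. Let $G(z)$ and $G(z)^{-1}$ be Gevrey matrices, let
$A(x)$ be a convergent matrix, and put $B=GAG^{-1}$. Suppose that formal
matrices $P(x,z)$ and $K(x)$, with no negative powers of $z$, satisfy
$$z\theta P+KP=PB,\qquad P(0,z)=1,$$
and that $N=K(0)$ is nilpotent. Then $K$ and all the coefficients of $P$ in $z$
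converge on a common neighbourhood of $x=0$.
\end{lemma}

\begin{proof}
Let the subscript $m$ denote the part of degree $m$ in $x$. We have $B_0=N$,
and for $m\geq1$
$$(mz+\ad N)P_m=R_m-K_m,\qquad
R_m=B_m+\sum_{0<j<m}(P_{m-j}B_j-K_jP_{m-j}).$$
Let $(\ad N)^\nu=0$ and put $\mathsf{D}f=(f-f|_{z=0})/z$. Since $K_m$ does not
depend on $z$,
$$P_m=\sum_{k=0}^{\nu-1}\frac{(-\ad N)^k}{m^{k+1}}\mathsf{D}^{k+1}R_m,\qquad
K_m=(R_m-\ad N\cdot P_m)|_{z=0}.$$
For $f=\sum f_kz^k$ with coefficients polynomial in $x$, put
$$\|f\|_l=\sum_k|f_k|\,\rho^k\frac{l!}{(k+l)!},$$
where $|f_k|$ is the sum of the norms of the coefficients of $f_k$. These norms
decrease with $l$ and satisfy
$$\|fg\|_{l+l'}\leq\|f\|_l\|g\|_{l'},\qquad
\|\mathsf{D}f\|_{l+1}\leq(l+1)\rho^{-1}\|f\|_l.$$
The first inequality follows from
$\binom{l+l'}{l}\leq\binom{k+k'+l+l'}{k+l}$. For small $\rho$, the numbers
$a_m=\|B_m\|_0$ grow at most exponentially. Put $y_m=\|P_m\|_{\nu m}+|K_m|$.
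Each use of $\mathsf{D}$ costs at most a factor $\nu m/\rho$, which the powers
of $m$ absorb. So there is a constant $\kappa$ with
$$y_m\leq \kappa\|R_m\|_{\nu(m-1)}
\leq \kappa\Big(a_m+\sum_{0<j<m}y_{m-j}(a_j+y_j)\Big).$$
Thus $\sum y_ms^m$ is majorized by the solution of $y=\kappa(a+ay+y^2)$ with
$y(0)=0$, where $a=\sum_{m\geq1}a_ms^m$. This solution converges by the
implicit function theorem. Finally, the coefficient of $z^k$ in $P_m$ is at
most $y_m\rho^{-k}k!\,2^{k+\nu m}$.
\end{proof}

\begin{proposition}\label{prop:blowup}
We have $\chi(Y)=\chi(X)+(r-1)\chi(Z)$.
\end{proposition}

\begin{proof}
Choose an ample class $H$ on $X$ such that $\varphi^*H-D$ is very ample. Give
$q$ a small positive value, and put $Q^\beta=\epsilon^{H\cdot\beta}$. By the
divisor equation, this amounts to translating the parameter of $Y$ by
$(\log\epsilon)\varphi^*H-(\log q)D$. That point lies in $\Omega_Y$ for
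$0<\epsilon\leq q$. So the quantum product of $Y$ is holomorphic in
$x=(\epsilon,t)$ near $0$. Similarly, the products of $X$ and $Z$ are
holomorphic near $\epsilon=0$ at any given point of $H(X)^T$ and $H(Z)^T$. At
$\epsilon=0$ they are the cup products.

We claim that $G=\Psi|_{x=0}$ and its inverse are Gevrey. At $x=0$, each
summand of the target has the connection $z\partial_z+\mu-z^{-1}E\cup$, where
$E$ is a scalar plus classes of degree at least $2$. Conjugation by $z^\mu$
shows that it is regular singular up to an exponential factor $e^{c/z}$. The
linear system in $z$ satisfied by $G$ has convergent coefficients, and it is
formally isomorphic to the endomorphisms of the target. So its only possible
slopes are $0$ and $1$. By Ramis' theorem \cite{Ram}, the formal solutions of
such a system are Gevrey. The same applies to $G^{-1}$.

Now $z\theta\Psi+K\Psi=\Psi A$, where
$$A=(\varphi^*H+t)*,\qquad
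K=\big((H+\theta\tau)*\big)\oplus
\bigoplus_j\big((H|_Z+\theta\varsigma_j)*\big).$$
Here $K(0)$ is the cup product with $H$, which is nilpotent. We apply Lemma
\ref{lem:gauge} to $P=\Psi G^{-1}$. It shows that the coefficients of $\Psi$
converge on a common neighbourhood, and that $K$ converges. Applying $K$ to the
units, we see that $\theta\Phi$ converges, and hence so does $\Phi$.

Fix a small $\epsilon>0$. After the translations above, $\Phi$ is an
equivariant biholomorphism from an open subset of $\Omega_Y$ to an open subset
of $\Omega_X\times\Omega_Z^{r-1}$. The map $\Psi$ identifies $\cF_Y$ with the
sum of the pullbacks of $\cF_X$ and $\cF_Z$ by the components of $\Phi$, which
are submersions. The $H^0$-coordinates of the $r$ factors shift the $r$ spectra
independently. So these spectra are disjoint at a general point.
\end{proof}

\subsection{The Grothendieck ring}
We could quote a projective bundle formula at this point, but for $\chi$ it
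follows from the blow-up formula.

\begin{lemma}\label{lem:bundle}
If $V$ is a vector bundle of rank $r\geq2$ on $Z$, then
$\chi(\bP(V))=r\chi(Z)$.
\end{lemma}

\begin{proof}
Embed $Z$ in $\bP(V\oplus\cO)$ with normal bundle $V$. In
$X=\bP(V\oplus\cO)\times\bP^1$ consider $Z_0=Z\times\{0\}$ and
$Z_1=Z\times\bP^1$. The blow-up of the product of their ideals can be obtained
in two ways. We can blow up $Z_0$ and then the strict transform of $Z_1$, which
is isomorphic to $Z_1$. Or we can blow up $Z_1$ and then the preimage of $Z_0$,
which is $\bP(V)$ and has codimension two. Proposition \ref{prop:blowup} gives
$$\chi(X)+r\chi(Z)+(r-1)\chi(Z_1)=\chi(X)+(r-1)\chi(Z_1)+\chi(\bP(V)).\qedhere$$
\end{proof}

Bittner \cite[Theorem 3.1 and Remark 3.2]{Bit} proved that the group $K_0$ is
generated by the connected smooth projective varieties, subject only to the
relations $[Y]-[D]=[X]-[Z]$ for blow-ups. By Proposition \ref{prop:blowup} and
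Lemma \ref{lem:bundle}, $\chi$ respects these relations, and
$\chi(X\times\bP^1)=2\chi(X)$. We have proved

\begin{theorem}\label{thm:measure}
The assignment $X\mapsto\chi(X)$ extends to a homomorphism of groups
$\chi:K_0\to\cA$ which vanishes on $(\bL-1)K_0$. The image of $\cN_n$ lies in
the span of the atoms of level less than $n$.
\end{theorem}

\section{Comparison of the two Frobenius manifolds}

In \S\S\ref{sec:continue}--\ref{sec:identify} the canonical class of $X$ is
nef.

\subsection{Continuation along an atom}\label{sec:continue}
The standard fundamental solution is
$$S_Xa=e^{-\tau_2/z}a-\sum_{\beta,m,i}\frac{e^{\tau_2\cdot\beta}}{m!}
\Big\langle\phi_i,\tau-\tau_2,\dots,\tau-\tau_2,
\frac{e^{-\tau_2/z}a}{z+\psi}\Big\rangle_{m+2,\beta}\phi^i,$$
where $\phi_i$ and $\phi^i$ are dual bases. It has the form $1+O(z^{-1})$,
preserves the pairing, and satisfies (see \cite[\S2]{Iri-G})
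\begin{equation}\label{eqn:S}
\nabla_vS_Xa=0,\qquad
\nabla_{z\partial_z}S_Xa=S_X(\mu-z^{-1}c_1(X))a.
\end{equation}
Its coefficients in $z^{-1}$ converge near $\Omega_X$. Indeed, by
\eqref{eqn:S} each is obtained from the previous one by termwise integration
along the rays $\tau-sh$, $s\geq0$.

\begin{lemma}\label{lem:nef}
For even $\tau$, the operator $E*-\tau_0$ is nilpotent. In particular $\cF_X$
is primary. Moreover, $e^{\tau_0/z}S_X$ and its inverse are polynomials in
$z^{-1}$.
\end{lemma}

\begin{proof}
Since $c_1(X)\cdot\beta\leq0$ for effective $\beta$, quantum multiplication by
a class of degree $k$ raises degrees by at least $k$ when $\tau$ is even. The
class $E-\tau_0$ has degree at least two, which gives the first claim. For the
second, the string equation removes $\tau_0$. The virtual dimension is at most
$\dim X+m-1$, and at most $b_1(X)$ of the $m$ insertions have degree less than
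two. So the powers of $\psi$ are bounded. The inverse is the adjoint at $-z$.
\end{proof}

Suppose that the quantum product continues analytically along a path $\gamma$
in $H(X)^T$ which starts in $\Omega_X$. We write $\cF_X^\gamma$ for the
resulting connection near the end of $\gamma$. The matrix $S_X$ continues as
well, since it solves a linear equation, and Lemma \ref{lem:nef} persists. We
say that a connection $\cF$ is {\em modelled on $X$ at $p$} if, near $p$, it is
isomorphic to $\tau^*\cF_X^\gamma$ for some such $\gamma$ and some submersion
$\tau$.

The next proof recovers a Frobenius manifold from a connection by means of an
opposite subspace, as in Barannikov \cite{Bar}.

\begin{lemma}\label{lem:propagate}
If a connection $\cF$ over $B$ is modelled on $X$ at one point $p$, then it is
modelled on $X$ at a dense set of points.
\end{lemma}

\begin{proof}
We pass to the universal cover of a tubular neighbourhood of $B$, and write
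$H=H(X)$. Near $p$, the isomorphism with $\tau^*\cF_X^\gamma$ gives a frame
$e:H\to\cF$.

{\em Step 1: continuation of the flat sections.} Let $u$ be the mean of the
eigenvalues of $\cU$, a holomorphic function of the even coordinates. Near $p$,
the function $u-\tau_0$ is nilpotent. Put
$$\nabla'=\nabla-d(u/z),\qquad \sigma=\exp(u/z)\,e\circ S_X(\tau).$$
By Lemma \ref{lem:nef}, $\sigma$ is a frame of $\cF[z^{-1}]$ near $p$, and
$\sigma$ and $\sigma^{-1}$ have poles of order at most some $b$. Also
$\nabla'_v\sigma=0$.

Let $\cG\subset\cF[z^{-1}]$ be the sum of the subsheaves
$\nabla'_{v_1}\cdots\nabla'_{v_k}\cF$, for all $k\geq0$ and all vector fields
$v_i$. Near $p$, the lattice $z^{-b}\sigma(H\otimes\cO[[z]])$ is stable under
$\nabla'_v$ and lies between $\cF$ and $z^{-2b}\cF$. Hence
$\cG\subset z^{-2b}\cF$ near $p$, and then everywhere by the identity theorem.
So $\cG/\cF$ is an increasing union of coherent subsheaves of
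$z^{-2b}\cF/\cF$, and it is coherent. Each $\cG/z^k\cG$ is therefore a coherent
sheaf with a flat connection, and its germs of horizontal sections extend
globally. It follows that $\sigma$ extends globally, with a pole of bounded
order. It still preserves the pairing. So it is invertible, and its inverse has
a pole of bounded order.

{\em Step 2: continuation of the frame.} The lattices
$\sigma^{-1}\cF\subset H((z))$ form a holomorphic family between
$z^bH[[z]]$ and $z^{-b}H[[z]]$. They are complementary to $z^{-1}H[z^{-1}]$
outside the zero set of a finite determinant, which does not vanish at $p$.
Outside this set there is a unique frame $e$ of $\cF$ with
$\sigma^{-1}e=1+O(z^{-1})$. It extends the frame that we had near $p$. By the
identity theorem, the pairing is constant in this frame, and
$$\nabla_v=\partial_v+z^{-1}A_v,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}\cU+\mu,$$
where $A_v$ and $\cU$ do not depend on $z$.

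{\em Step 3: continuation of the coordinates.} The $H$-valued one-form
$v\mapsto A_v1$ equals $d\tau$ near $p$, so it is closed. It is surjective
outside a further analytic set which misses $p$. The remaining points form a
connected dense open set. Along any path $\delta$ in it from $p$, the map
$\tau$ continues as a submersion. Near $p$, the form $A$ and the matrix $\cU$
are pulled back by $\tau$, and everything is $T$-equivariant. These conditions
persist along $\delta$. So $A$ descends to an analytic continuation of the
quantum product along $\tau\circ\delta$, and $\cF$ is modelled on $X$ at the
end of $\delta$.
\end{proof}

\begin{proposition}\label{prop:atom}
A primary connection which is equivalent to $\cF_X$ is modelled on $X$ at a
dense set of points.
\end{proposition}

\begin{proof}
The connection $\cF_X$ is modelled on $X$. By Lemma \ref{lem:propagate}, it
remains to show that for a submersion $g$, the connection $\cF$ is modelled on
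$X$ somewhere if and only if $g^*\cF$ is.

If $\cF$ is, then by the lemma it is so at a point in the image of $g$, and we
pull back. Conversely, let $g^*\cF\cong\tau^*\cF_X^\gamma$ near a point, with
frame $e$. For $v$ tangent to the fibres of $g$, the operator $\nabla_v$ has no
pole in $z$. Hence $d\tau(v)*=0$. So $d\tau(v)=0$ and $\nabla_ve=0$, which means
that $\tau$ and $e$ descend along $g$.
\end{proof}

\subsection{The identification}\label{sec:identify}
We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X$ and $X'$ be smooth projective varieties with nef canonical classes, and
let $n=\dim X\geq1$. Suppose that for some positive integers $a$ and $a'$, one
of the following holds:
\begin{enumerate}
\item $a[X]-a'[X']\in\bZ+(\bL-1)K_0$;
\item $h^{n,0}(X)\neq0$ and $a[X]-a'[X']\in\cN_n$.
\end{enumerate}
Then there are a path $\gamma$ from $\Omega_X$ along which the big quantum
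product of $X$ continues analytically, an equivariant biholomorphism $f$ from a
neighbourhood in $H(X')$ of a point of $\Omega_{X'}$ to a neighbourhood in
$H(X)$ of the end of $\gamma$, and an isomorphism of connections with pairing
$$\Psi:\cF_{X'}\longrightarrow f^*\cF_X^\gamma .$$
Both $\Psi$ and $\Psi^{-1}$ are polynomials in $z$. We have
$\Psi=S_X(f)\,\bU\,S_{X'}^{-1}$, where $\bU=z^{-\mu}Vz^{\mu'}$ for a constant
isomorphism $V:H(X')\to H(X)$. The differential of $f$ identifies the quantum
products, the units and the Euler fields.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:nef}, $\chi(X)$ and $\chi(X')$ are single atoms. The atom
$\chi(X)$ has rank greater than one, so it is not the atom of a point. In case
(2) it has level $n$. In either case Theorem \ref{thm:measure} shows that its
coefficient in $a\chi(X)-a'\chi(X')$ is zero. Since $\cA$ is free,
$\chi(X)=\chi(X')$.

By Proposition \ref{prop:atom}, near some point of $\Omega_{X'}$ there are a
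submersion $f$ and an isomorphism $\Psi:\cF_{X'}\to f^*\cF_X^\gamma$, formal in
$z$. The even and odd ranks of the two connections agree, so $f$ is a local
biholomorphism. Modulo $z$, conjugation by $\Psi$ takes $v*$ to $df(v)*$ and
$E'*$ to $E*$. This gives the last assertion. It also shows that $f$ preserves
the $H^0$-coordinate up to nilpotents, because this coordinate is the
eigenvalue of $\cU$.

By Lemma \ref{lem:nef}, the exponential factors cancel in
$\bU=S_X(f)^{-1}\Psi S_{X'}$, and $\bU$ is a formal Laurent series in $z$. By
\eqref{eqn:S} it is constant on the base, and $V=z^{\mu}\bU z^{-\mu'}$
satisfies
$$z\partial_zV=c_1(X)V-Vc_1(X').$$
The operator on the right is nilpotent, so only the coefficient of $z^0$ in $V$
can be nonzero. Thus $\Psi=S_X(f)\bU S_{X'}^{-1}$ is a Laurent polynomial in
$z$, and it has no negative powers. The same holds for $\Psi^{-1}$.
\end{proof}

The path in Theorem \ref{thm:main} lies in the big parameter space. For
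Calabi-Yau manifolds we can project it to the K\"ahler moduli space. Recall
that the {\em A-model variation of Hodge structure} is the quantum connection
restricted to $H^{1,1}(X)$ and $z=1$, with its pairing and the filtration by
the subspaces $H^{\leq k}(X)$.

\begin{theorem}\label{thm:small}
Let $X$ and $X'$ be projective $n$-folds with trivial canonical bundles, which
satisfy (1) or (2) of Theorem \ref{thm:main}. Then the A-model variation of
Hodge structure of $X$ continues along a path in $H^{1,1}(X)$ to one which is
isomorphic, after a local biholomorphism $H^{1,1}(X')\to H^{1,1}(X)$, to that
of $X'$ near a point of $\Omega_{X'}$.
\end{theorem}

\begin{proof}
Since $c_1=0$, the dimension axiom shows that the quantum product and
$e^{\tau_0/z}S_X$ are polynomials in the coordinates outside $H^2$. This
persists along $\gamma$. So they continue along the projection of $\gamma$ to
$H^{1,1}(X)$, for all values of the other coordinates.

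We restrict to $T$-fixed points. There $f$ preserves $\tau_0$, so we may drop
this coordinate on both sides. For $\lambda>0$, let $\lambda\cdot\tau$ multiply
$\tau_{2k}$ by $\lambda^{1-k}$. Homogeneity gives
$S_X(\lambda\cdot\tau,\lambda z)=\lambda^{-\mu}S_X(\tau,z)\lambda^{\mu}$, and
also $\bU(\lambda z)=\lambda^{-\mu}\bU(z)\lambda^{\mu'}$. Hence
$$\lambda^{-\mu}\Psi(\tau',z/\lambda)\lambda^{\mu'}
=S_X(\lambda\cdot f(\tau'),z)\,\bU(z)\,S_{X'}(\lambda\cdot\tau',z)^{-1}.$$
Fix the components of $\tau'$ other than $\tau'_2$, and put
$g(\tau'_2)=f(\tau')_2$. As $\lambda\to\infty$, the right hand side tends to
$$\Psi_1=S_X(g(\tau'_2))\,\bU\,S_{X'}(\tau'_2)^{-1}.$$
All these matrices are Laurent polynomials of bounded degree. So $\Psi_1$ has
no negative powers of $z$, and likewise for its inverse.

Thus $\Psi_1$ identifies the quantum connection of $X'$ over $H^{1,1}(X')$ with
the pullback by $g$ of that of $X$. Modulo $z$ it conjugates $v*$ to $dg(v)*$,
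so $dg$ is injective. The same argument for $f^{-1}$ gives
$h^{1,1}(X)\leq h^{1,1}(X')$, so $g$ is a local biholomorphism. Finally,
$\Psi_1$ and its inverse are polynomial in $z$ and homogeneous of degree zero,
with $\deg z=2$. At $z=1$ they therefore preserve the filtrations.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:main} also gives information about $K_0$. If $X$
has nef canonical class and positive dimension, then no nonzero multiple of
$[X]$ lies in $\bZ+(\bL-1)K_0$. In particular $[X]$ is not a Laurent polynomial
in $\bL$ in $K_0[\bL^{-1}]$. This applies to fake projective planes and to the
Barlow surface, although they have the Hodge structures of rational surfaces.
\end{remark}

\subsection{Double mirrors}\label{sec:examples}
Theorems \ref{thm:main} and \ref{thm:small} apply to every $\bL$-equivalent
pair of Calabi-Yau $n$-folds, since $\bL^k-1$ is a multiple of $\bL-1$. We end
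with four sources of examples. Below, $\equiv$ denotes congruence modulo
$(\bL-1)K_0$.

{\em Pfaffians and Grassmannians.} Take a general $l$-dimensional space of skew
forms on $\bC^l$, with $l=7$ or $9$. Let $X\subset G(2,l)$ consist of the
planes which are isotropic for all these forms. Let $X'\subset\bP^{l-1}$
consist of the forms with three-dimensional kernel. Both are Calabi-Yau
manifolds of dimension $l-4$. Following Borisov \cite{Bor}, consider the
variety of triples consisting of a form up to scale, a plane isotropic for it,
and a line in the plane. Projecting to the plane, and to the pair of the form
and the line, we get
$$l(l-1)^2+2[X]\equiv l^2(l-2)+l+2[X'].$$
So condition (1) holds. For $l=7$ these are R{\o}dland's threefolds. They have
Picard number one and degrees $42$ and $14$, so they are neither birational nor
deformation equivalent.

{\em Isotropic Grassmannians.} For $k\geq1$, let $F$ and $F'$ be the
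Grassmannians of isotropic subspaces of dimensions $2k-1$ and $2k$ in a
symplectic $\bC^{6k-2}$. The variety of flags is a $\bP^{2k-1}$-bundle over
each of them; it is one of Kanemitsu's roofs \cite{Kan}. A general section of
$\cO(1,1)$ pushes forward to sections of ample bundles of rank $2k$ on $F$ and
$F'$, with anticanonical determinants. The zero loci $X$ and $X'$ are
Calabi-Yau manifolds of dimension $6k^2-5k$. Projecting the divisor of the
section in the two ways gives
$$(2k-1)[F]+[X]\equiv(2k-1)[F']+[X'].$$
Since $F$ and $F'$ have cell decompositions, condition (1) holds. We know of no
earlier comparison of their quantum cohomologies for $k\geq2$.

{\em Fibrations.} Let Calabi-Yau $n$-folds $X$ and $X'$ be fibred over the same
variety $B$. Suppose that their generic fibres are $\bL$-equivalent over
$\bC(B)$. The relation spreads out over a dense open subset of $B$, and the
rest of $X$ and $X'$ has dimension less than $n$. So condition (2) holds,
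whatever the singular fibres are. For example, the generic fibres may be a
curve $\Sigma$ of genus one with a line bundle of degree five and the curve
$\operatorname{Pic}^2\Sigma$, which are $\bL$-equivalent by Shinder-Zhang
\cite{Shi-Zha}.

{\em Geometric phases.} Let $X$ be the smooth projective zero locus of a
section $s$ of a vector bundle on a smooth quasi-projective variety. Let $Y$ be
the total space of the dual bundle, and let $w:Y\to\bC$ be the pairing with
$s$. Let $X'$, $Y'$ and $w'$ be a second such datum. A birational map between
$Y$ and $Y'$ is a {\em $K$-equivalence} if it is resolved by projective
morphisms from a smooth variety $\widetilde Y$ which have the same relative
canonical divisor.

\begin{proposition}\label{prop:phases}
If a $K$-equivalence between $Y$ and $Y'$ takes $w$ to $w'$, then
$\chi(X)=\chi(X')$.
\end{proposition}

\begin{proof}
If $r$ is the rank of the bundle, then $[w^{-1}(0)]-[w^{-1}(1)]=\bL^r[X]$. So
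it suffices to show that the fibres of $w$ and $w'$ have the same $\chi$. We
use an argument which is standard for Euler characteristics (see Aluffi
\cite{Alu}).

We may assume that the relative canonical divisor $\sum a_jD_j$ of
$p:\widetilde Y\to Y$ has simple normal crossings. Give a point $y$ the weight
$\prod_{D_j\ni y}(1+a_j)^{-1}$. For a closed subset $Z\subset Y$, let
$I(Z)\in\cA\otimes\bQ$ be the weighted sum of the $\chi$ of the strata of
$p^{-1}(Z)$. We claim that $I(Z)=\chi(Z)$. This proves the proposition, since
the weights are the same for $Y$ and $Y'$.

Blow up $\widetilde Y$ in a smooth centre of codimension $c$ which has normal
crossings with $\sum D_j$. Let $b_1,\dots,b_c$ be the numbers $a_j$ of the
divisors containing the centre, completed by zeros. The new divisor has
coefficient $a$ with $1+a=\sum(1+b_i)$. Over each stratum of the centre it is,
Zariski locally, a product with $\bP^{c-1}$ and its coordinate hyperplanes.
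Since $\chi$ kills multiples of $\bL-1$, only the $c$ coordinate points
contribute. Their weights add up to
$$\sum_i(1+a)^{-1}\prod_{l\neq i}(1+b_l)^{-1}=\prod_l(1+b_l)^{-1},$$
times the unchanged factors of the other divisors. So $I(Z)$ does not change.

After compactifying $p$, we can connect $Y$ to $\widetilde Y$ by such blow-ups
and their inverses, all lying over $Y$. This follows from Hironaka's
principalization and the weak factorization theorem \cite[Theorem 0.3.1]{AKMW}.
The claim is trivial for $\widetilde Y=Y$, so it holds in general.
\end{proof}

The proofs of Theorems \ref{thm:main} and \ref{thm:small} use (1) and (2) only
through the equality $\chi(X)=\chi(X')$. Now let a connected reductive group
$G$ act on a vector space with trivial determinant, and let $w$ be an invariant
polynomial. Call a nonempty GIT quotient a {\em geometric phase} if $G$ acts
freely on the semistable locus, and the quotient together with $w$ is of the
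form above, with $X$ a connected Calabi-Yau manifold. Any two such quotients
are projective over the affine quotient. They are birational, and the
translation invariant volume form induces nowhere vanishing volume forms on
them which agree. So they are $K$-equivalent, and we obtain

\begin{theorem}
The Calabi-Yau manifolds of any two geometric phases of a gauged linear sigma
model have big quantum connections which are analytic continuations of each
other, in the sense of Theorem \ref{thm:main}.
\end{theorem}

\end{document}
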